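\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{que}[prop]{Question}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{\it Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\oV}{\overline{V}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Proj}{Proj}
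\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}

\title{On unboundedness of flops of smooth fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that elementary flops of smooth fourfolds are unbounded: a fiber of the flopping contraction can have arbitrarily many irreducible components while its second Betti number is one. The flopped fourfolds are smooth as well, and the local volumes of the contracted singularities tend to zero. The same then holds in every dimension at least four, in contrast with the classification of threefold flops.
\end{abstract}

\maketitle

\section{Introduction}

Birational minimal models are connected by flops \cite{Kaw08}, and it is a basic problem to describe the flops that can occur in a given dimension. Let $f\colon Y\to X$ be a flopping contraction of a smooth variety, and let $F$ be its fiber over a point $x\in X$. We call $f$ \emph{elementary at $x$} if $b_2(F)=1$. This means that the relative Picard number is one over all small analytic neighbourhoods of $x$. Any finiteness statement needs such a condition, since the small resolutions of $x_1x_2=x_3^k-x_4^k$ contract chains of $k-1$ curves.

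For threefolds the elementary contractions are very restricted. The fiber $F$ is a smooth rational curve \cite{Rei83}, and by a theorem of Katz and Morrison \cite{KM92}, a general hyperplane section of $x\in X$ has type $A_1$, $D_4$, $E_6$, $E_7$ or $E_8$ (see \cite{Wem26} for a recent survey). There are still infinitely many singularities $x\in X$, but each of them degenerates to one of five. In particular, their local volumes $\hvol(x,X)$, in the sense of \cite{Li18}, have a positive lower bound. One would like to know whether anything of this kind survives in higher dimensions.

\begin{que} \label{que:bdd}
Fix $n$, and consider all flopping contractions $f\colon Y\to X$ of smooth $n$-folds that are elementary at a point $x\in X$.
\begin{enumerate}
    \item Do the fibers $f^{-1}(x)$ form a bounded family?
    \item Are the local volumes $\hvol(x,X)$ bounded away from zero?
\end{enumerate}
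\end{que}

The known classification results for fourfolds suggest a positive answer. If $Y$ is symplectic, then $f$ is locally the contraction in a Mukai flop and $F\cong \bP^2$ \cite{WW03}. For $K$-negative contractions of smooth fourfolds, Kawamata \cite{Kaw89} proved that the nontrivial fibers of a small extremal contraction are planes, and Andreatta and Wi\'sniewski \cite{AW98} classified the isolated two-dimensional fibers. It is known that a flop can destroy smoothness in dimension four (see e.g. \cite{FS26}), but this already happens for toric flops, whose elementary local models form a finite list. In general, lower bounds on volumes are what the recent boundedness theorems for singularities and contractions require \cite{XZ24,HQZ25,FW26}. Such bounds hold along the minimal model programs of a fixed variety of general type \cite{HQZ25}, and part (2) asks for one that depends only on the dimension. We are not aware of a previous answer to either part for any $n\ge 4$.

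Our main result shows that both parts fail for fourfolds.

\begin{thm}[=Theorem \ref{thm:family}+Propositions \ref{prop:flop} and \ref{prop:volume}] \label{main:fourfold}
For every integer $N\ge 3$ there exist a smooth quasi-projective fourfold $Y$ with $K_Y\sim 0$, a flopping contraction $f\colon Y\to X$ and a point $x\in X$ such that:
\begin{enumerate}
    \item the fiber $F=f^{-1}(x)$ has $N$ irreducible components, all of them rational surfaces, and $H^2(F,\bZ)\cong\bZ$;
    \item $x\in X$ is a terminal hypersurface double point, and the flop of $f$ is smooth;
    \item $\hvol(x,X)\le 32/N^2$.
\end{enumerate}
\end{thm}

Taking products with affine spaces settles Question \ref{que:bdd} in all the remaining dimensions.

\begin{cor}[=Corollary \ref{cor:all dim}]
Both parts of Question \ref{que:bdd} have a negative answer for every $n\ge 4$, even if the flopped variety is also required to be smooth. Moreover, the singularities $x\in X$ do not all degenerate to members of a single bounded family of klt singularities.
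\end{cor}

\subsection{Strategy of the proof}

We do not write down equations for $x\in X$. Instead, we make the fiber $F$ part of a projective surface $G$, which is a degenerate K3 surface, and obtain $Y$ from the Hilbert scheme of $G$. The model for this is the approach of Friedman and Miranda \cite{FM83} to smoothing cusp singularities (see also \cite{Eng18}): one smooths a normal crossing surface over a curve, and then contracts all of its components but one.

That construction gives crepant resolutions with many exceptional components, but it cannot be used as it stands, for two reasons. The contracted components are divisors, so the contraction is not small. They also give independent cohomology classes, so $b_2(F)$ grows with their number.

We therefore smooth over a surface, and let the components of $G$ meet at points of the form $x_1x_3=x_2x_4=0$. The deformation $x_1x_3=t_1$, $x_2x_4=t_2$ of such a point has smooth total space, as in Mumford's degenerations of abelian surfaces \cite{Mum72}. The four branches meet like the squares of a grid, and we wind a row of $N$ squares into a spiral. Each square is a Hirzebruch surface, attached to the previous one along both a section and a fiber. It thus adds a copy of $\bA^2$ to $F$ and leaves $H^2(F,\bZ)$ unchanged. A chain of ruled surfaces whose rulings all have the same degree is also suggested by the gauge theories with antisymmetric matter in \cite{IMS97}, although we use nothing from there.

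The main point is to show that two parameters suffice to make the total space smooth, however long the spiral is. As in \cite{Fri83,CLM93}, this is governed by the sheaf $\cT^1_G$ of local first order deformations. This sheaf has degree zero on all but four of the double curves. However, the double curves of degree zero form just two strands, and each quadruple point lies once on each strand. The two ends of the spiral provide enough positivity to move the strands independently, see Section \ref{ss:smoothing}. Finally, the contraction is small because an exceptional divisor would cut out, on a nearby K3 surface, a reduced curve whose self-intersection is too negative.

\subsection{Structure of the article}

Section \ref{s:prelim} recalls what we need about flops, local volumes, pinching and deformations. We construct the surface $G$ in Section \ref{ss:surface} and study its deformations in Section \ref{ss:smoothing}. The flopping contraction is produced in Section \ref{ss:proof}. In Section \ref{ss:applications} we describe its flop and estimate the local volume.

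\section{Preliminaries} \label{s:prelim}

\subsection{Notation and conventions}

The ground field is $\bC$, and our terminology for singularities is that of \cite{KM98}. Line bundles are often written additively. Local equations are understood in the analytic topology. Fibers of birational morphisms are given their reduced structure.

A set of reduced projective schemes is \emph{bounded} if its members are all reductions of closed fibers of one projective morphism of schemes of finite type. The number of irreducible components is bounded on such a set.

\subsection{Flopping contractions}

\begin{defn}
A \emph{flopping contraction} of a smooth variety $Y$ is a projective birational morphism $f\colon Y\to X$ onto a normal variety, such that the exceptional locus has codimension at least two and $K_Y$ is numerically trivial over $X$. It is \emph{elementary} at $x\in X$ if $b_2(f^{-1}(x))=1$.
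\end{defn}

In this situation $R^if_*\cO_Y=0$ for $i>0$ by Kawamata--Viehweg vanishing. The exponential sequence therefore identifies $H^2(f^{-1}(x),\bZ)$ with the group of germs of analytic line bundles along $f^{-1}(x)$. Since $f$ is small and $Y$ is smooth, this is the analytic local class group of $x\in X$. Thus the singularities in Theorem \ref{main:fourfold} have analytic class group $\bZ$.

Let $L$ be an $f$-ample divisor and $\Delta=f_*L$. Then $Y=\Proj_X\bigoplus_{j\ge0}\cO_X(j\Delta)$, and the \emph{flop} of $f$ is
\[
Y^+=\Proj_X\bigoplus_{j\ge0}\cO_X(-j\Delta).
\]
The latter algebra is finitely generated by \cite{BCHM}. If $f$ is elementary at $x$, then near $x$ the flop does not depend on $L$.

\subsection{Local volumes}

Let $x\in X$ be a klt singularity of dimension $n$, and let $w$ be a real valuation centered at $x$ with finite log discrepancy $A_X(w)$. Put
\[
\fa_m(w)=\{g\in\cO_{X,x}\mid w(g)\ge m\},\qquad
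\vol(w)=\limsup_{m\to\infty}\frac{\dim_\bC \cO_{X,x}/\fa_m(w)}{m^n/n!}.
\]

\begin{defn}[\cite{Li18}]
The \emph{local volume} $\hvol(x,X)$ is the infimum of $A_X(w)^n\vol(w)$ over all such $w$.
\end{defn}

It is positive by \cite{Li18}.

\begin{lem}[\cite{BL21}] \label{lem:lsc}
The local volume is lower semicontinuous, in the Zariski topology, in $\bQ$-Gorenstein flat families of klt singularities over a normal variety.
\end{lem}

In particular, the local volume does not increase under an isotrivial degeneration of klt singularities. By Noetherian induction, it has a positive lower bound on any bounded family, that is, on the fibers of finitely many families as in the lemma.

\subsection{Pinching}

Call a scheme \emph{admissible} if it is reduced and proper over $\bC$, and each of its finite subsets lies in an affine open set. Reduced projective schemes are admissible.

\begin{lem}[{\cite[Th\'eor\`emes 2.2 and 5.4]{Fer03}}] \label{lem:pinch}
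Let $S$ and $Z$ be admissible, let $C\subseteq S$ be a reduced closed subscheme with ideal $I_C$, and let $g\colon C\to Z$ be finite. Then the pushout $W=S\sqcup_C Z$ exists and is admissible. Moreover:
\begin{enumerate}
    \item $Z\to W$ is a closed embedding, and $\nu\colon S\to W$ is finite and restricts to an isomorphism $S\setminus C\cong W\setminus Z$.
    \item The functions on $W$ are the pairs of functions on $S$ and $Z$ that agree on $C$. In particular, there is an exact sequence
    \[
    0\to \nu_*I_C\to\cO_W\to\cO_Z\to0.
    \]
    \item Line bundles on $S$ and $Z$, with an isomorphism between their pullbacks to $C$, glue to a line bundle on $W$. Its sections are the pairs of sections that agree on $C$.
\end{enumerate}
\end{lem}

\subsection{Deformations of local complete intersections} \label{ss:deformation}

Let $G$ be a reduced local complete intersection in a smooth projective variety $\bP$, with normal bundle $\cN$. Put $\cT^1_G=\mathcal{E}xt^1(\Omega_G,\cO_G)$. This sheaf is supported on $\Sing G$ and fits in an exact sequence
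\begin{equation} \label{eq:T1}
0\to T_G\to T_\bP|_G\to\cN\to\cT^1_G\to0.
\end{equation}
The Hilbert scheme of $\bP$ has tangent space $H^0(G,\cN)$ at $[G]$, and it is smooth there if $H^1(G,\cN)=0$ (see e.g. \cite{Ser06}).

\begin{lem} \label{lem:smooth total space}
Let $0\in B$ be a smooth pointed variety and let $Y\subseteq\bP\times B$ be a flat family with fiber $G$ over $0$. Then $Y$ is smooth at $y\in G$ if and only if the composition $T_0B\to H^0(G,\cN)\to\cT^1_G\otimes\bC(y)$ is surjective.
\end{lem}

\begin{proof}
By flatness, $Y$ is defined near $y$ by lifts of a regular sequence defining $G$. Up to sign, the Jacobian matrix of these equations is the natural map $T_y\bP\oplus T_0B\to\cN\otimes\bC(y)$. Now apply \eqref{eq:T1}.
\end{proof}

Suppose that $G$ is a surface with two smooth branches crossing normally along a curve. Let $N'$ and $N''$ be the normal bundles of the curve in the two branches. Then along this curve there is a canonical isomorphism \cite{Fri83}
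\begin{equation} \label{eq:Friedman}
\cT^1_G\cong N'\otimes N''.
\end{equation}
If $G$ is locally given by $uv=0$ in a smooth threefold, it sends the class of the deformation $uv=\varepsilon$ to $\partial_u\otimes\partial_v$.

\section{Unboundedness}

Throughout this section we fix an integer $N\ge3$. All the results in the introduction will be deduced from the following statement and its proof.

\begin{thm} \label{thm:family}
There exist a smooth pointed affine surface $0\in B$, a smooth fourfold $Y$ with $K_Y\sim0$, a flat projective morphism $\pi\colon Y\to B$ whose general fiber is a K3 surface, and a flopping contraction $f\colon Y\to X$ over $B$, such that:
\begin{enumerate}
    \item the scheme-theoretic fiber of $X$ over $0$ is a normal surface whose only singular point $x$ is a hypersurface double point;
    \item $F=f^{-1}(x)$ is a union of $N$ rational surfaces, with $H^2(F,\bZ)\cong\bZ$ and $H^4(F,\bZ)\cong\bZ^N$.
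\end{enumerate}
\end{thm}

\subsection{A degenerate K3 surface} \label{ss:surface}

We first describe the components of the central fiber $G$ of $\pi$. Each comes with an anticanonical curve, which we call its boundary.

Let $T_1,\dots,T_N$ be copies of the Hirzebruch surface $\bF_2$. On $T_i$, let $\sigma_i$ be the negative section and $\phi_i$ a fiber. Put $C_i=\sigma_i+\phi_i$ and $p_i=\sigma_i\cap\phi_i$. For $i<N$, choose a section $\sigma_i'$ disjoint from $\sigma_i$ and a second fiber $\phi_i'$, and put
\[
C_i'=\sigma_i'+\phi_i',\qquad a_i=\sigma_i\cap\phi_i',\qquad b_i=\sigma_i'\cap\phi_i,\qquad q_i=\sigma_i'\cap\phi_i'.
\]
On $T_N$, choose instead a smooth curve $\lambda\in|\sigma_N+3\phi_N|$ not passing through $p_N$, and put
\[
C_N'=\lambda,\qquad a_N=\sigma_N\cap\lambda,\qquad b_N=\lambda\cap\phi_N.
\]
The curve $\lambda$ is rational with $\lambda^2=4$, and it meets each of $\sigma_N$ and $\phi_N$ transversally at one point. The boundary of $T_i$ is $C_i+C_i'\sim-K_{T_i}$.

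For the last component, take a nodal plane cubic and identify its smooth locus with $\bG_m$, using a flex as the origin. Choose ten distinct points of $\bG_m$ whose product is $1$, and let $V$ be the blowup of $\bP^2$ at these points. The boundary of $V$ is the strict transform $D\sim-K_V$ of the cubic. We have $D^2=-1$. Let $o$ be the node of $D$, let $\ell$ be the pullback of a line, and set
\[
H_V=\ell+3D.
\]
By the choice of the ten points, $H_V|_D\cong\cO_D$. Moreover, $H_V^2=10$, and $H_V$ has positive degree on every irreducible curve other than $D$.

We now glue these surfaces using Lemma \ref{lem:pinch}. Start with a curve $F_0=\zeta\cong\bP^1$ and two distinct points $v_0,v_1$ on it. Let $g_1\colon C_1\to F_0$ map each of $\sigma_1,\phi_1$ isomorphically onto $\zeta$, with $p_1\mapsto v_0$ and $a_1,b_1\mapsto v_1$. Set $F_1=T_1\sqcup_{C_1}F_0$.

Suppose that $F_i$ has been constructed for some $i<N$, and that $a_i$ and $b_i$ have the same image $v_i\in F_i$. Choose isomorphisms
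\begin{equation} \label{eq:gluing}
(\sigma_{i+1};p_{i+1},a_{i+1})\cong(\sigma_i';b_i,q_i),\qquad
(\phi_{i+1};p_{i+1},b_{i+1})\cong(\phi_i';a_i,q_i).
\end{equation}
The two resulting maps to $F_i$ both send $p_{i+1}$ to $v_i$, so they define a finite morphism $g_{i+1}\colon C_{i+1}\to F_i$. Set $F_{i+1}=T_{i+1}\sqcup_{C_{i+1}}F_i$. The points $a_{i+1}$ and $b_{i+1}$ have the same image $v_{i+1}$, namely that of $q_i$, so the induction continues. Put $F=F_N$.

Finally, choose an isomorphism from the normalization of $D$ to $\lambda$ that sends the two points over $o$ to $a_N$ and $b_N$. It induces a finite morphism $g\colon D\to F$, and we set
\[
G=V\sqcup_DF.
\]
We are free to compose $g$ with the action of an element of $\bG_m$ on $D$, and we use this freedom in the next lemma.

\begin{lem} \label{lem:line bundles}
Put $e=2N+2$. For a suitable choice of $g$, there are line bundles $L$ and $H$ on $G$ with the following properties.
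\begin{enumerate}
    \item $H^2(F,\bZ)\cong\bZ$ is generated by $c_1(L|_F)$, and $H^4(F,\bZ)\cong\bZ^N$.
    \item $H|_F$ is trivial, and the pullbacks of $H$ and $L$ to $V$ are $H_V$ and $-eD$.
    \item $A=L+eH$ is ample. In particular, $G$ is projective.
    \item $L^2=-2(N+1)(N+2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $L=\cO_{\bP^1}(1)$ on $F_0$. The ample divisor $L_i=\sigma_i+(2i+1)\phi_i$ on $T_i$ satisfies
\[
L_i\cdot\phi_i=1,\qquad L_i\cdot\sigma_i=2i-1,\qquad L_i\cdot(\sigma_i+2\phi_i)=2i+1,\qquad L_i^2=4i.
\]
A line bundle on $C_i$ is determined by its degrees on the two components. Since $\sigma_i'\sim\sigma_i+2\phi_i$, induction on $i$ shows that $g_i^*L\cong L_i|_{C_i}$, so that $L$ extends to $F_i$ with pullback $L_i$ on $T_i$. As $F_i\setminus F_{i-1}=T_i\setminus C_i\cong\bA^2$, restriction gives $H^2(F,\bZ)\cong H^2(F_0,\bZ)$, and $H^4(F,\bZ)\cong\bZ^N$. This proves (1).

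The line bundles $g^*L$ and $\cO_D(-eD)$ both have degree $e$, because $L_N\cdot\lambda=2N+2$. An element $c\in\bG_m$ acts on $\Pic^e(D)$ as translation by $c^{\pm e}\in\Pic^0(D)\cong\bG_m$, so this action is transitive. We choose $g$ so that $g^*L\cong\cO_D(-eD)$, and extend $L$ to $G$ by gluing it to $\cO_V(-eD)$. We define $H$ by gluing $\cO_F$ to $H_V$. This gives (2).

The pullback of $A$ to $T_i$ is $L_i$, and its pullback to $V$ is $e(\ell+2D)$. The divisor $\ell+2D$ has square $9$, degree $1$ on $D$, and positive degree on all other irreducible curves. Hence it is ample, and (3) follows. Lastly,
\[
L^2=\sum_{i=1}^N4i-e^2=-2(N+1)(N+2).\qedhere
\]
\end{proof}

We use the same names for the curves in $T_i$ and their images in $G$. The $2N$ double curves of $G$ are then $\zeta$, $\sigma_2,\dots,\sigma_N$, $\phi_2,\dots,\phi_N$ and $\lambda$.

\begin{lem} \label{lem:singularities}
Away from $v_0,\dots,v_N$, the surface $G$ is smooth or has two smooth branches crossing normally. At the remaining points it has the following local equations:
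\begin{enumerate}
    \item $x_3^2=x_2^2(x_1^2-4x_2)$ at $v_0$;
    \item $x_1x_2x_3=0$ at $v_1$, the coordinate axes being $\zeta,\sigma_2,\phi_2$;
    \item $x_1x_3=x_2x_4=0$ at $v_i$ for $2\le i\le N$, the coordinate axes being $\sigma_i,\phi_{i+1},\sigma_{i+1},\phi_i$ in this order.
\end{enumerate}
Here $\phi_{N+1}$ and $\sigma_{N+1}$ stand for the branches of $\lambda$ at $a_N$ and $b_N$. In particular, $G$ is a local complete intersection.
\end{lem}

\begin{proof}
By Lemma \ref{lem:pinch}(2), the functions on $G$ are the functions on $V\sqcup T_1\sqcup\dots\sqcup T_N$ that agree along each pair of identified curves. The same holds for analytic functions, as analytification is exact. This gives the first assertion.

By \eqref{eq:gluing}, the branches of $G$ at $v_1$ are the germs at $a_1,p_2,b_1$. Those at $v_i$, for $i\ge2$, are the germs at $q_{i-1},a_i,p_{i+1},b_i$, where $p_{N+1}$ means $o\in V$. In both cases they are glued cyclically in the order listed. In the second case the consecutive branches are glued along $\sigma_i,\phi_{i+1},\sigma_{i+1},\phi_i$.

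Choose a coordinate $x_j$ on the $j$-th of these curve germs. On a branch of $G$ containing this germ, extend $x_j$ to a function vanishing on the other boundary germ. The local ring of $G$ then consists of the tuples in $\prod_j\bC\{x_j,x_{j+1}\}$ that agree on the common axes. These are the functions on the union of the $(x_j,x_{j+1})$-planes, which proves (2) and (3).

At $v_0$ the same choice of coordinates gives the ring
\[
\{h\in\bC\{\alpha,\beta\}\mid h(t,0)=h(0,t)\}.
\]
It contains every symmetric function, and it contains an antisymmetric function exactly when that function is divisible by $\alpha\beta$. Hence it is generated by
\begin{equation} \label{eq:v0}
x_1=\alpha+\beta,\qquad x_2=\alpha\beta,\qquad x_3=\alpha\beta(\alpha-\beta),
\end{equation}
and (1) follows.
\end{proof}

\begin{lem} \label{lem:cohomology}
We have $\omega_G\cong\cO_G$. For all $k\ge0$, we have $H^1(G,kH)=0$ and $H^0(G,kH)=H^0(V,kH_V)$. Moreover, $H$ is globally generated.
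\end{lem}

\begin{proof}
The sheaf $\cO_{T_i}(-C_i)$ has no cohomology. By Lemma \ref{lem:pinch}(2) and induction, $H^0(F,\cO_F)=\bC$ and $H^j(F,\cO_F)=0$ for $j>0$. The same lemma gives
\[
0\to\nu_*\cO_V(K_V+kH_V)\to\cO_G(kH)\to\cO_F\to0,
\]
where $\nu\colon V\to G$ is the natural map. We have $H^1(V,K_V+kH_V)=0$, by Kawamata--Viehweg vanishing if $k>0$ and by the rationality of $V$ if $k=0$. Hence $H^1(G,kH)=0$, and $H$ has a section that vanishes nowhere on $F$. Since $H^0(F,\cO_F)=H^0(D,\cO_D)$, Lemma \ref{lem:pinch}(3) gives $H^0(G,kH)=H^0(V,kH_V)$. As $|\ell+3D|$ has no base points outside $D$, it follows that $H$ is globally generated.

By Lemma \ref{lem:singularities}, $\omega_G$ is a line bundle. Its pullback to $T_i$ or $V$ is the canonical bundle twisted by the boundary, since this holds outside finitely many points. So all these pullbacks are trivial. The sequence above with $k=0$ gives $h^0(\omega_G)=h^2(\cO_G)=1$. On each component of $G$, a nonzero section of $\omega_G$ vanishes either identically or nowhere. As $G$ is reduced and connected, it vanishes nowhere.
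\end{proof}

\subsection{Smoothing with two parameters} \label{ss:smoothing}

The fiber of $\cT^1_G$ at a quadruple point has dimension two. By Lemma \ref{lem:smooth total space}, a deformation with smooth total space must therefore move the two local equations independently, at all the points $v_2,\dots,v_N$ at once. The next result shows that this is possible to first order.

\begin{prop} \label{prop:T1}
The sheaf $\cT^1_G$ is globally generated, and $H^1(G,\cT^1_G)=0$.
\end{prop}

\begin{proof}
We first compute $\cT^1_G$ at each $v_i$. We also compare its generators with the line bundle $N'\otimes N''$ of \eqref{eq:Friedman}, which is defined on the whole normalization of each double curve.

At a quadruple point, the cokernel of the Jacobian matrix is
\[
\bC\{x_2,x_4\}/(x_2x_4)\oplus\bC\{x_1,x_3\}/(x_1x_3).
\]
The first summand is generated by the deformation $x_1x_3=\varepsilon$, $x_2x_4=0$. Along the $x_2$-axis and the $x_4$-axis this corresponds to $\partial_{x_1}\otimes\partial_{x_3}$, which generates $N'\otimes N''$ at the origin. The second summand behaves in the same way.

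At $v_1$, the stalk is $\bC\{x_1,x_2,x_3\}/(x_1x_2,x_2x_3,x_1x_3)$, generated by the deformation $x_1x_2x_3=\varepsilon$. Along the $x_1$-axis this corresponds to $x_1^{-1}\partial_{x_2}\otimes\partial_{x_3}$. So the generator has a simple pole on each of the three axes.

At $v_0$, the stalk is generated by the deformation $\Phi=\varepsilon$, where $\Phi=x_3^2-x_2^2(x_1^2-4x_2)$. It surjects onto the local ring $\bC\{x_1\}$ of $\zeta$, and the kernel has finite length by \eqref{eq:Friedman}. Near a point of $\zeta$ with $x_1\ne0$ we have
\[
\Phi=(x_3-x_2r)(x_3+x_2r),\qquad r=x_1\sqrt{1-4x_2/x_1^2}.
\]
Use the coordinates \eqref{eq:v0}. On the branch containing $\{\beta=0\}$, the first factor vanishes and the second is $2x_1^2\beta+O(\beta^2)$. On the branch containing $\{\alpha=0\}$, the second factor vanishes and the first is $-2x_1^2\alpha+O(\alpha^2)$. So the generator corresponds to $-\frac14x_1^{-4}\partial_\beta\otimes\partial_\alpha$ and has a pole of order four.

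Let $\mu\colon\Xi\to\Sing G$ be the partial normalization that separates $\sigma_i\cup\sigma_{i+1}$ from $\phi_i\cup\phi_{i+1}$ at $v_i$, for each $2\le i\le N$. The computations above give an exact sequence
\begin{equation} \label{eq:T1 and M}
0\to Q\to\cT^1_G\to\mu_*\cM\to0,
\end{equation}
where $Q$ has finite length and $\cM$ is a line bundle on $\Xi$. The curve $\Xi$ is the union of $\zeta$ and a cycle $\Xi_0$ of smooth rational curves
\[
\sigma_2,\sigma_3,\dots,\sigma_N,\lambda,\phi_N,\dots,\phi_3,\phi_2.
\]
They meet in the reduced point $v_1$, which is the node $\sigma_2\cap\phi_2$ of $\Xi_0$.

The degree of $\cM$ on a component of $\Xi$ is $\deg N'+\deg N''$ plus the orders of the poles found above. The normal bundle of the immersed curve $D\subseteq V$ has degree $D^2-2=-3$. We obtain:
\[
\begin{array}{c|c|c|c}
\text{curve} & \deg N'+\deg N'' & \text{poles} & \deg\cM\\ \hline
\zeta & -2+0 & 4+1 & 3\\
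\sigma_2 & -2+2 & 1 & 1\\
\phi_2 & 0+0 & 1 & 1\\
\sigma_i\ (3\le i\le N) & -2+2 & 0 & 0\\
\phi_i\ (3\le i\le N) & 0+0 & 0 & 0\\
\lambda & 4-3 & 0 & 1
\end{array}
\]

Thus $\cM$ is trivial on the two disjoint chains
\[
\Xi_\sigma=\sigma_3\cup\dots\cup\sigma_N,\qquad\Xi_\phi=\phi_3\cup\dots\cup\phi_N.
\]
The other three components of $\Xi_0$ join $\Xi_\sigma$, $\Xi_\phi$ and $v_1$ in pairs, and $\cM$ has degree one on each of them. A section of $\cO_{\bP^1}(1)$ can be prescribed arbitrarily at two points, and is determined by these values. Hence a section of $\cM|_{\Xi_0}$ is the same as an arbitrary choice of a constant on $\Xi_\sigma$, a constant on $\Xi_\phi$, and a value at $v_1$. In particular, $\cM|_{\Xi_0}$ is globally generated and $h^0(\cM|_{\Xi_0})=3$. Since $\chi(\cM|_{\Xi_0})=3$, we also have $H^1(\cM|_{\Xi_0})=0$.

The exact sequence
\[
0\to\cO_\zeta(2)\to\cM\to\cM|_{\Xi_0}\to0
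\]
now shows that $H^1(\Xi,\cM)=0$, that all sections over $\Xi_0$ extend to $\Xi$, and that $\cM$ is globally generated. For $2\le i\le N$, the scheme $\mu^{-1}(v_i)$ consists of two reduced points, one on $\Xi_\sigma$ and one on $\Xi_\phi$. The sections of $\cM$ take independent values at them. Since $\mu$ is an isomorphism over all other points, $\mu_*\cM$ is globally generated. As $Q$ has finite length, the proposition follows from \eqref{eq:T1 and M}.
\end{proof}

We next realize these first order deformations in a family to which both $L$ and $H$ extend. For $m\gg0$, the line bundles
\[
A_1=mA+H,\qquad A_2=(m+1)A+H
\]
are very ample and satisfy $H^1(G,A_j)=0$. Note that $L$ and $H$ are integral linear combinations of $A_1$ and $A_2$. Use them to embed $G$ in a product $\bP=\bP^{r_1}\times\bP^{r_2}$, and let $\cN$ be the normal bundle.

\begin{prop} \label{prop:unobstructed}
We have $H^1(G,\cN)=0$, and the map $H^0(G,\cN)\to H^0(G,\cT^1_G)$ is surjective.
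\end{prop}

\begin{proof}
Let $\cN'$ be the kernel of $\cN\to\cT^1_G$. By Proposition \ref{prop:T1}, it is enough to show that $H^1(G,\cN')=0$. Restrict the Euler sequence of $\bP$ to $G$:
\[
0\to\cO_G^{\oplus2}\to\cE=A_1^{\oplus(r_1+1)}\oplus A_2^{\oplus(r_2+1)}\to T_\bP|_G\to0.
\]
Let $\cA\subseteq\cE$ be the preimage of $T_G$. Then $\cE/\cA\cong\cN'$ by \eqref{eq:T1}. Since $H^1(G,\cE)=0$, it suffices to prove that $H^2(G,\cA)=0$. By Serre duality and Lemma \ref{lem:cohomology}, this amounts to $\Hom(\cA,\cO_G)=0$.

Let $\psi\colon\cA\to\cO_G$ be a homomorphism. Its restriction to $\cO_G^{\oplus2}$ is a pair of constants $(\gamma_1,\gamma_2)$. Let $S$ be one of the smooth surfaces $T_1,\dots,T_N,V$. Pulling back the Euler sequence by the differential of $S\to\bP$ gives an extension
\[
0\to\cO_S^{\oplus2}\to\cA_S\to T_S\to0.
\]
Its class in $H^1(S,\Omega_S)^{\oplus2}$ is $(c_1(A_1|_S),c_1(A_2|_S))$, up to a nonzero scalar. Outside the boundary of $S$ we have $\cA_S=\cA$, so there $\psi$ defines a homomorphism $\psi_S\colon\cA_S\to\cO_S$.

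We claim that $\psi_S$ extends to all of $S$. Near a general point of a double curve, write $G=\{uv=0\}$ in coordinates $u,v,z$, and consider the branch $\{v=0\}$. A local splitting of the Euler sequence gives compatible splittings $\cA=\cO_G^{\oplus2}\oplus T_G$ and $\cA_S=\cO_S^{\oplus2}\oplus T_S$. The vector fields $\partial_z$ and $u\partial_u$ are sections of $T_G$, and the latter is annihilated by $v$. Hence $\psi(u\partial_u)$ is annihilated by $v$, and so it is divisible by $u$. It follows that $\psi_S(\partial_z)$ and $\psi_S(\partial_u)$ are regular. Thus $\psi_S$ is regular outside finitely many points. Since $S$ is smooth and $\cA_S$ is locally free, the claim follows.

The existence of $\psi_S$ means that
\[
\gamma_1c_1(A_1|_S)+\gamma_2c_1(A_2|_S)=0\quad\text{in }H^1(S,\Omega_S).
\]
For $S=V$ the two classes are linearly independent, because $H_V$ and $-eD$ are. So $\gamma_1=\gamma_2=0$. Each $\psi_S$ is then a regular $1$-form on a smooth projective rational surface, and hence is zero. As $G$ is reduced, we get $\psi=0$.
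\end{proof}

\subsection{Proof of Theorem \ref{thm:family}} \label{ss:proof}

\begin{proof}
We begin with the construction of $Y$. The sheaf $\cT^1_G$ is globally generated and supported on a curve. Its fibers have dimension two at $v_2,\dots,v_N$ and at most one elsewhere. Hence two general sections generate it: they generate the fibers at the finitely many $v_i$, the first has only finitely many zeros on the curve, and the second does not vanish at these. By Proposition \ref{prop:unobstructed}, they lift to a basis of a plane $\Pi\subseteq H^0(G,\cN)$, and the Hilbert scheme of $\bP$ is smooth at $[G]$.

Choose a smooth affine surface $B$, locally closed in the Hilbert scheme, that passes through $0=[G]$ with tangent plane $\Pi$. Let $\pi\colon Y\to B$ be the universal family. In what follows we shrink $B$ around $0$ whenever needed. By Lemma \ref{lem:smooth total space} and the properness of $\pi$, we may assume that $Y$ is smooth. Since $G$ is connected, we may also assume that $Y$ is connected. The line bundles $A_1$ and $A_2$ come from $\bP$, so $L$ and $H$ extend to $Y$. We keep the same names for the extensions, and we may assume that $L+eH$ is $\pi$-ample.

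By Lemma \ref{lem:cohomology} and cohomology and base change, a nowhere vanishing section of $\omega_G$ lifts to a section of $\omega_{Y/B}$, and
\begin{equation} \label{eq:base change}
H^0(Y,kH)\otimes_{\cO(B)}\bC(0)\cong H^0(G,kH)=H^0(V,kH_V)\qquad\text{for all }k\ge0.
\end{equation}
So we may assume that $K_Y\sim0$ and that $H$ is globally generated on $Y$. A general fiber $Y_b$ is smooth with trivial canonical bundle. It has $h^0(\cO_{Y_b})=1$ and $h^1(\cO_{Y_b})=0$ by semicontinuity, so it is a K3 surface.

Next we define the contraction
\[
f\colon Y\to X=\Proj\bigoplus_{k\ge0}H^0(Y,kH).
\]
The variety $X$ is normal, $f_*\cO_Y=\cO_X$, and $L$ is $f$-ample. By \eqref{eq:base change}, the scheme-theoretic fiber of $X$ over $0$ is $\oV=\Proj\bigoplus_kH^0(V,kH_V)$. This is the normal surface obtained from $V$ by contracting $D$ to a point $x$. The singularity $x\in\oV$ is a cusp, so it is minimally elliptic with fundamental cycle $D$. By \cite[Theorem 3.13]{Lau77}, it has multiplicity $\max\{2,-D^2\}=2$ and embedding dimension $\max\{3,-D^2\}=3$. This gives (1).

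Since $H|_F$ is trivial, we have $f^{-1}(x)=F$, and (2) follows from Lemma \ref{lem:line bundles}(1). The fibers of $f$ over $\oV\setminus\{x\}$ are single points. Hence $f$ is an isomorphism in a neighbourhood of $G\setminus F$, and in particular it is birational.

It remains to show that $f$ is small. After shrinking $B$, we only need to rule out an $f$-exceptional prime divisor $E$ that meets $G$. For such a divisor, $E\cap G\subseteq F$. So the pullback of $E$ to $V$ is $cD$ for some integer $c\ge0$. By Lemma \ref{lem:line bundles}(1), we have $\cO_Y(E)|_F\equiv-jL|_F$ for some integer $j$. Comparing degrees on $D$ gives $c=je$. Therefore
\[
\cO_Y(E)|_G\equiv-jL|_G,\qquad j\ge0.
\]
Suppose that $j=0$. Then $E$ misses the image of $V$, and it either contains or misses each of the other components of $G$. As $G$ is connected, $E$ misses $G$, contrary to our assumption. So $j\ge1$.

Let $E_b$ be the restriction of $E$ to a general fiber $Y_b$. By flatness and Lemma \ref{lem:line bundles}(4),
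\begin{equation} \label{eq:too negative}
E_b^2=-2j^2(N+1)(N+2)\le-40.
\end{equation}
In particular $E$ dominates $B$, and $E_b$ is a nonempty reduced curve. Since $\dim f(E)\le2$, it is contracted by the birational morphism $f|_{Y_b}$. Its components therefore have a negative definite intersection matrix. A projective K3 surface has Picard number at most $20$, so there are at most $19$ components. Each has self-intersection at least $-2$ by adjunction, and distinct components meet nonnegatively. Hence $E_b^2\ge-38$, which contradicts \eqref{eq:too negative}. So $f$ is small. As $K_Y\sim0$, it is a flopping contraction.
\end{proof}

\subsection{Applications} \label{ss:applications}

We keep the notation above, and let $t_1,t_2$ be a regular system of parameters at $0\in B$. By Theorem \ref{thm:family}(1), we can choose generators $\bar u_1,\bar u_2,\bar u_3$ of the maximal ideal of $\cO_{\oV,x}$ such that $\cO_{\oV,x}/(\bar u_1,\bar u_2)$ has basis $1,\bar u_3$. For any lifts $u_1,u_2,u_3\in\cO_{X,x}$, Nakayama's lemma for complete rings gives
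\begin{equation} \label{eq:double cover}
\widehat{\cO}_{X,x}=R+R\,u_3,\qquad R=\bC[[t_1,t_2,u_1,u_2]].
\end{equation}
This allows us to describe the flop by Koll\'ar's argument for double points \cite{Kol89}.

\begin{prop} \label{prop:flop}
The singularity $x\in X$ is a terminal hypersurface double point. After shrinking $X$ around $x$, the flop $Y^+$ of $f$ is smooth, and its fiber over $x$ is isomorphic to $F$.
\end{prop}

\begin{proof}
We have $K_X\sim0$, and $f$ is a small resolution, so $X$ is terminal. It is singular at $x$, since a birational morphism to a smooth variety has exceptional locus of pure codimension one. By \eqref{eq:double cover}, the four-dimensional normal domain $\widehat{\cO}_{X,x}$ is a finite extension of $R$ of degree at most two. It is not equal to $R$, so it is free with basis $1,u_3$. Thus $x\in X$ is a hypersurface double point.

Let $\iota$ be the covering involution of $\widehat X=\Spec\widehat{\cO}_{X,x}$, and let $\Delta$ be the pullback of $f_*L$ to $\widehat X$. The divisor $\Delta+\iota^*\Delta$ is pulled back from the factorial ring $R$, so $\iota^*\Delta\sim-\Delta$. Hence $\iota$ lifts to an isomorphism $Y\times_X\widehat X\cong Y^+\times_X\widehat X$. It follows that the fiber of $Y^+$ over $x$ is isomorphic to $F$, and that $Y^+$ is smooth along it.
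\end{proof}

We turn to the local volume. Let $S_i\subseteq Y$ be the image of $T_i$, and let $w$ be the order of vanishing along the surface $S_1$. This is a divisorial valuation centered at $x\in X$, and $A_X(w)=A_Y(w)=2$. The next lemma says that, up to order $N$, the only functions seen by $w$ are those coming from $B$.

\begin{lem} \label{lem:deep functions}
We have $\cO_{X,x}=\bC[t_1,t_2]+\fa_N(w)$.
\end{lem}

\begin{proof}
Let $h\in\cO_{X,x}$ satisfy $w(h)<N$. We regard $h$ as a regular function on a neighbourhood of $F$ in $Y$. The maximal ideal of $Y$ at the generic point of $S_1$ is generated by $t_1$ and $t_2$. So the initial form of $h$ is a homogeneous polynomial $P\in\bC(T_1)[t_1,t_2]$ of degree $w(h)$. It suffices to show that $P$ has constant coefficients, for then $w(h-P)>w(h)$ and we can repeat the argument.

For general $\tau\in\bC$, let $Y_\tau=\{t_2=\tau t_1\}\subseteq Y$. Near $G$, the function $t_1$ cuts out $G$ in $Y_\tau$. By Lemma \ref{lem:smooth total space} and the choice of $\Pi$, the threefold $Y_\tau$ is smooth at the smooth points of $G$ and at the general point of each double curve. Let $n_i\ge0$ be the order of $h|_{Y_\tau}$ along $S_i$, and $n_{N+1}\ge0$ its order along the image of $V$. We have $n_1=w(h)$, since $P(1,\tau)\ne0$. As consecutive components meet at smooth points of $Y_\tau$, all the $n_i$ are finite. Put
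\[
d_0=0,\qquad d_i=n_i-n_{i+1}\quad(1\le i\le N).
\]
Let $h_i$ be the nonzero rational function on $T_i$ obtained by restricting $h/t_1^{n_i}$ from $Y_\tau$. It is regular outside the boundary of $T_i$, and $h_1=P(1,\tau)$.

At a general point of a double curve, we can write $t_1=uv$ in local coordinates on $Y_\tau$. Let $n'$ and $n''$ be the orders of $h$ along $\{u=0\}$ and $\{v=0\}$. Then $h$ is divisible by $u^{n'}v^{n''}$, so the restriction of $h/t_1^{n'}$ to $\{u=0\}$ has order at least $n''-n'$ along the double curve. Along $\zeta$, both branches belong to $S_1$ and $n'=n''$. We conclude that
\begin{equation} \label{eq:concavity}
\operatorname{div}(h_i)-d_{i-1}C_i+d_iC_i'\ge0\qquad(1\le i\le N).
\end{equation}
The nef class $\phi_i$ has degree one on both $C_i$ and $C_i'$. Intersecting it with \eqref{eq:concavity} gives $d_i\ge d_{i-1}$. Therefore $d_1\ge0$, and
\[
N>n_1=n_{N+1}+d_1+\dots+d_N\ge Nd_1.
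\]
So $d_1=0$. Now \eqref{eq:concavity} shows that $h_1$ has no poles, so $P(1,\tau)$ is a constant function on $T_1$. Since this holds for infinitely many $\tau$, all the coefficients of $P$ are constant.
\end{proof}

\begin{prop} \label{prop:volume}
We have $\hvol(x,X)\le32/N^2$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:deep functions}, we may subtract from $u_1$ and $u_2$ polynomials in $t_1,t_2$ without constant term, so as to arrange that $w(u_1),w(u_2)\ge N$. They remain lifts of $\bar u_1$ and $\bar u_2$, so \eqref{eq:double cover} still holds. Since $w(t_1)=w(t_2)=1$, the vector space $\cO_{X,x}/\fa_m(w)$ is spanned by the monomials
\[
t_1^{i}t_2^{j}u_1^{k}u_2^{l}u_3^{\varepsilon},\qquad\varepsilon\in\{0,1\},\quad i+j+N(k+l)<m.
\]
There are $\frac{2}{N^2}\cdot\frac{m^4}{4!}+O(m^3)$ of them. Hence $\vol(w)\le2/N^2$, and $\hvol(x,X)\le2^4\vol(w)\le32/N^2$.
\end{proof}

This completes the proof of Theorem \ref{main:fourfold}. We finish with the statement in arbitrary dimension.

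\begin{cor} \label{cor:all dim}
Let $n\ge4$. Consider the flopping contractions $f\colon Y\to X$ of smooth $n$-folds that are elementary at a point $x\in X$ and whose flop is smooth. The fibers $f^{-1}(x)$ are not bounded, and the local volumes $\hvol(x,X)$ accumulate at zero. Moreover, no bounded family of klt singularities contains an isotrivial degeneration of every such $x\in X$.
\end{cor}

\begin{proof}
Take the product of the contraction in Theorem \ref{main:fourfold} with $\bA^{n-4}$. Its flop is $Y^+\times\bA^{n-4}$, and its fiber over $(x,0)$ is $F$, which has $b_2=1$ and $N$ irreducible components. The order of vanishing along $S_1\times\{0\}$ has log discrepancy $n-2$. Its volume is at most $2/N^2$, by the count in Proposition \ref{prop:volume} with $n-4$ more variables of weight one. So
\[
\hvol\bigl((x,0),X\times\bA^{n-4}\bigr)\le\frac{2(n-2)^n}{N^2}.
\]
Letting $N\to\infty$ proves the first two assertions. The last one then follows from Lemma \ref{lem:lsc}.
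\end{proof}

\begin{rem}
Our examples are local over $X$, and we make no claim that the singularities $x\in X$ are isolated. The construction does not decide Question \ref{que:bdd} for isolated singularities, or for contractions with irreducible fibers.
\end{rem}

\end{document}
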